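\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tg}{\Gamma(m,\theta)}
\newcommand{\diag}{\mathcal{D}}
\newcommand{\pres}{\langle S\ |\ R \rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[The temperature model of random groups]
{The phase transition in the\\ temperature model of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{random group, temperature model, collapse, isoperimetric inequality}

\subjclass[2020]{Primary: 20P05; secondary: 20F05, 20F06, 20F67, 05C10.}


\begin{abstract}
In the temperature model, a group on $m$ generators is given by a random
presentation in which every reduced word $w$ is a relator independently with
probability $(2m-1)^{-\theta|w|}$. We prove that this group is infinite with
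positive probability if and only if $\theta>1/2$. This follows from an
isoperimetric inequality which holds at every density below $1/2$, however
widely the lengths of the relators are spread.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a set of $m\ge2$ generators and put $q=2m-1$. For $\theta>0$, let
$R$ be the random set which contains each non-empty reduced word $w$ over
$S\cup S^{-1}$ independently with probability $q^{-\theta|w|}$. The group
$\tg=\pres$ is the random group in the \textit{temperature model}. The expected
number of relators of length $\ell$ is of order $q^{d\ell}$, where $d=1-\theta$
plays the role of the density. In particular, for $\theta\le1$ the presentation
is almost surely infinite. No parameter tends to infinity here, and with
positive probability every generator is a relator. The natural question is
therefore whether $\tg$ is infinite with positive probability.

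For relators of a single length the corresponding question is well understood.
Gromov~\cite{G93} introduced the density model, in which one chooses
$q^{d\ell}$ random relators of length $\ell\to\infty$. With probability tending
to~$1$ the resulting group is infinite and hyperbolic if $d<1/2$, and has at most two
elements if $d>1/2$; a complete proof is due to Ollivier~\cite{O04}. Ollivier's
argument also covers lengths whose ratios are bounded. It applies to quotients
of hyperbolic groups as well, and so it can be iterated along a sequence of lengths
which grows sufficiently fast. Lengths with no restriction on their ratios were
handled by Ol'shanskii~\cite{Ol92}, but only for a fixed number of relators
(see also Champetier~\cite{Ch95}).

None of these results applies to the temperature model, where every length
occurs and the number of relators is exponential in the length. The model
appears in Ollivier's list of open problems~\cite[Section~IV.k]{O05}. The
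transition is expected to occur at density $1/2$, and the obstacle is that the local to
global principle for isoperimetric inequalities requires relators of comparable
lengths. As far as we know, the problem has remained open. Our main result
settles it.

\begin{theorem}\label{th1}
Let $m\ge2$ and $\theta>0$.
\begin{enumerate}
\item[(i)] If $\theta\le1/2$, then almost surely $\tg$ is trivial.
\item[(ii)] If $\theta>1/2$, then with positive probability $\tg$ is infinite,
torsion-free, of cohomological dimension at most two, and a direct limit of
hyperbolic groups. Almost surely, one obtains a group with these properties by
deleting finitely many relators.
\item[(iii)] If $\theta\le1$, then almost surely every homomorphism from $\tg$
to a finitely presented group is trivial.
\end{enumerate}
\end{theorem}

Parts (i) and (iii) are elementary, and the content of the theorem is part~(ii)
for $1/2<\theta\le1$. By~(iii), the infinite groups obtained in this range are
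not finitely presented and have no proper subgroups of finite index.

We deduce (ii) from a more general statement. Let $0\le d<1/2$. For each
$\ell\ge L$, let $R_\ell$ be a random set of cyclically reduced words of length
$\ell$. We say that $R=\bigcup_{\ell\ge L}R_\ell$ \textit{has density at most}
$d$ if the sets $R_\ell$ are independent and, for every $\ell$ and every set $U$
of words of length $\ell$,
\begin{equation}\label{eq:density}
\Pr(U\subseteq R_\ell)\le q^{-(1-d)\ell|U|}.
\end{equation}
The \textit{area} $A(\diag)$ of a van Kampen diagram $\diag$ is the sum of the
boundary lengths of its cells.

\begin{theorem}\label{th2}
Let $m\ge2$, $0\le d<1/2$ and $0<\eps<1-2d$. There are constants $c>0$ and $L_0$
such that the following holds for every $L\ge L_0$. If
$R=\bigcup_{\ell\ge L}R_\ell$ has density at most $d$, then with probability at
least $1-e^{-cL}$ every reduced van Kampen diagram $\diag$ over $R$ satisfies
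\[ |\partial\diag|\ge(1-2d-\eps)A(\diag), \]
the presentation $\pres$ is aspherical and defines an infinite torsion-free
group, and every finite subset of $R$ defines a hyperbolic group.
\end{theorem}

There are at least $q^\ell$ cyclically reduced words of length $\ell$, so
(\ref{eq:density}) holds when $R_\ell$ consists of at most $q^{d\ell}$
independent uniformly chosen words. Thus Theorem~\ref{th2} extends the
hyperbolicity of random groups at density below $1/2$ to an arbitrary set of
lengths, and it contains Ol'shanskii's theorem. The constant $1-2d$ is the one
found by Ollivier~\cite{O07} for a single length, where it is optimal.

Our starting point is the argument by which Antoniuk, Friedgut and
\L uczak~\cite[Section~3]{AFL} approached the critical density in the triangular
model. Following~\cite{O04}, they check an isoperimetric inequality on small
abstract diagrams by the first moment method, and then apply the local to global
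principle of Gromov and Papasoglu~\cite{P96}. Their observation is that the
number of cells in a `small' diagram need not be bounded. By Tutte's enumeration
there are only exponentially many planar shapes, so this number can grow with
the parameters of the model. They also suggest that going further may need a
stronger local to global principle.

We take their observation to its limit. In our setting a long cell can be
surrounded by arbitrarily many short ones, so the diagrams which we regard as
local have no bound at all on the number of cells. What is bounded is the depth
of a hierarchy in which the cells are ordered by length. A theorem of
Dvo\v{r}\'ak and Sereni~\cite{DS} on planar graphs allows us to cut every diagram
into such pieces, and Tutte's enumeration pays for the union bound over their
shapes. A long cell meets the same short relators many times, so a plain first
moment computation is not available. Instead we reveal the relators in the order
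of their lengths, and summarize what the short ones impose on the long ones by
non-negative functions of mean at most one.

In the next section we derive Theorem~\ref{th1} from Theorem~\ref{th2}. The
last section, which is the main part of the paper, contains the proof of
Theorem~\ref{th2}.

\section{Proof of Theorem~\ref{th1}}

Parts (i) and (iii) follow from the second Borel--Cantelli lemma. For (ii) we
need to pass to cyclically reduced words and to dispose of the short relators.

\begin{proof}[Proof of Theorem~\ref{th1}]
Fix $s\in S$. For even $\ell\ge4$, consider the reduced words $w$ of length
$\ell$ which begin and end with $s$. There are at least $q^{\ell-3}$ of them.
The words $sw$ are reduced too, and the pairs $\{w,sw\}$, taken over all such
$\ell$ and $w$, are pairwise disjoint.

If $\theta\le1/2$, then each pair is contained in $R$ with probability at least
$q^{-\ell-1}$. These events are independent and the sum of their probabilities
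diverges. Hence almost surely one of them occurs, and then $s=1$ in $\tg$. This
proves~(i).

Now let $\theta\le1$, and let $\pi$ be a homomorphism from the free group on $S$
to some group, with $\pi(s)\ne1$. Each pair contains a word outside the kernel
of $\pi$, and this word belongs to $R$ with probability at least $q^{-\ell-1}$.
Thus, almost surely, $\pi$ does not factor through $\tg$. There are only countably
many finitely presented groups, and countably many homomorphisms from the free
group on $S$ to each of them. This gives~(iii).

Finally, let $\theta>1/2$. Every non-empty reduced word can be written uniquely,
without cancellation, as $uwu^{-1}$ with $w$ cyclically reduced. Let $\bar R$ be
the set of the words $w$ obtained in this way from the elements of $R$. It
defines the same group as $R$, and the events $\{w\in\bar R\}$ are independent.
The expected number of elements of $R$ which give a particular $w$ is at most
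\[ \sum_{j\ge0}2q^jq^{-\theta(|w|+2j)}=C_\theta\, q^{-\theta|w|},
\qquad\text{where } C_\theta<\infty . \]
It follows that $\Pr(w\in\bar R)\le C_\theta q^{-\theta|w|}$, that
$\Pr(w\notin\bar R)>0$, and that almost surely each $w$ comes from finitely many
elements of $R$.

Choose $d$ with $\max\{0,1-\theta\}<d<1/2$. For all large $L$, the set
$\bar R_{\ge L}$ of words in $\bar R$ of length at least $L$ has density at
most~$d$. By Theorem~\ref{th2}, with probability at least $1-e^{-cL}$ the group
$\langle S\ |\ \bar R_{\ge L}\rangle$ has all the properties listed in~(ii).
Letting $L\to\infty$ we obtain the second assertion of~(ii). For a fixed $L$,
the event that $\bar R$ has no word shorter than $L$ has positive probability
and is independent of $\bar R_{\ge L}$. This gives the first assertion.
\end{proof}

The same proof works if only cyclically reduced words are admitted as relators.

\section{Proof of Theorem~\ref{th2}}

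We begin by fixing our conventions on diagrams. Throughout the section all
relators are cyclically reduced and have length at least $L\ge3$. A
\textit{diagram} over a set $R$ of relators is a finite connected graph $\diag$
embedded in the sphere, possibly with loops and multiple edges, which carries
the following structure.
\begin{itemize}
\item Every oriented edge is labelled by a letter of $S\cup S^{-1}$, and opposite
orientations have inverse labels.
\item All faces, with at most one exception, are called \textit{cells}. If there
is an exceptional face, then $\diag$ is a \textit{van Kampen diagram} and
$\partial\diag$ is the boundary walk of this face. Otherwise $\diag$ is
\textit{spherical}.
\item Every cell $f$ is given a relator $r(f)\in R$, a \textit{base corner} and
a direction, so that the boundary walk of $f$ which starts at the base corner
reads $r(f)$.
\end{itemize}
We write $|f|$ for the length of $r(f)$, and $A(\diag)=\sum_f|f|$. The sides of
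$f$ are numbered $1,\dots,|f|$ along its boundary walk. For $1\le i<|f|$, the
corner between sides $i$ and $i+1$ gets the number~$i$; the base corner has no
number. An edge is \textit{inner} if both its sides belong to cells, and
$I(\diag)$ denotes the number of inner edges.

A diagram is \textit{reduced} if there is no edge whose two sides have the same
number in two cells with the same relator. Two such cells form a cancellable
pair in the usual sense. Hence, by van Kampen's lemma~\cite[Chapter~V]{LS},
every word which is trivial in $\pres$ can be read on the boundary of a reduced
van Kampen diagram.

Our aim is to show that $I(\diag)$ cannot be much larger than $dA(\diag)$. The
advantage of counting inner edges, as in Odrzyg\'o\'zd\'z's work on non-planar
diagrams~\cite{Od}, is that the diagram can then be cut into pieces of any
shape.

The letters of a random reduced word are not independent, so we change
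coordinates. Fix a bijection $\iota:S\cup S^{-1}\to\mathbb Z/2m\mathbb Z$ and let
$Q=(\mathbb Z/2m\mathbb Z)\setminus\{0\}$, so that $|Q|=q$ and $Q=-Q$. For a
reduced word $r=a_1\cdots a_\ell$ put
\[ \tau_i(r)=\iota(a_{i+1})-\iota(a_i^{-1})\in Q\qquad(1\le i<\ell). \]
Every element of $Q^{\ell-1}$ is equal to $\tau(r)=(\tau_i(r))_i$ for exactly
$2m$ reduced words~$r$. The \textit{variable} of the corner $i$ of a cell $f$ is
the pair $(r(f),i)$, and the \textit{value} of this variable is $\tau_i(r(f))$.

A vertex of a diagram is \textit{smooth} if it has degree two and both its
corners are numbered corners of cells. Its \textit{sign} is $\sigma=1$ if the two
boundary walks pass through it in the same direction, and $\sigma=-1$ otherwise.
At a smooth vertex of a reduced diagram, with corners $(f,i)$ and $(f',i')$, we
have
\begin{equation}\label{eq:link}
\tau_i(r(f))=\sigma\,\tau_{i'}(r(f'))\qquad\text{and}\qquad
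(r(f),i)\ne(r(f'),i').
\end{equation}
The equality holds because the two walks read equal or mutually inverse words of
length two. Suppose that the two variables were the same, and let
$r(f)=a_1\cdots a_\ell$. For $\sigma=1$ the diagram would not be reduced. For
$\sigma=-1$ we would have $a_ia_{i+1}=(a_ia_{i+1})^{-1}$, which is impossible in
a reduced word.

The inner edges split into \textit{arcs}, that is, maximal paths whose interior
vertices are smooth. The \textit{weight} of an arc is the number of its interior
vertices. On each side of an arc these vertices occupy consecutively numbered
corners of one cell, and they all have the same sign.

A diagram with $F\ge1$ cells has at most $4F$ arcs. To see this, note that a
vertex of degree one can only lie in the exceptional face. Remove such vertices
repeatedly; this does not change the arcs. If what remains is a cycle, there are
at most $F$ arcs. Otherwise, suppressing the vertices of degree two gives a plane
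graph with minimum degree at least three and at most $F+1$ faces. By Euler's
formula it has fewer than $3F$ edges, and the base corners cut these edges in at
most $F$ further places.

We now describe the substitute for the local to global principle. A graph has
\textit{treedepth} at most $b$ if there is a rooted forest on its vertex set, in
which every path from a root has at most $b$ vertices, such that every edge of
the graph joins a vertex to one of its ancestors. We count each vertex among its
own ancestors and descendants, so loops and multiple edges do not affect
treedepth. We use the following result of~\cite{DS}.

\begin{theorem}[Dvo\v{r}\'ak--Sereni]\label{thm:DS}
For every positive integer $a$ there is an integer $b$ with the following
property. Every finite planar graph $G$ admits a random set $Z$ of vertices such
that $\Pr(v\in Z)\le1/a$ for each vertex $v$, and $G-Z$ always has treedepth at
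most $b$.
\end{theorem}

The forest given by this theorem has nothing to do with the lengths of the
cells, while we need a hierarchy in which longer cells come first. In a graph
with vertex weights $w$, call $u$ a \textit{superior} of $v$ if there is a path
from $v$ to $u$, possibly trivial, all of whose vertices have weight at most
$w(u)$.

\begin{lemma}\label{lem:trim}
For every $\eta>0$ there is an integer $h$ with the following property. Let $G$
be a finite planar multigraph with positive weights $w$ on its vertices and
edges, such that the edges at each vertex $v$ have total weight at most $w(v)$.
Let $A$ be the total weight of the vertices. Then one can delete edges of total
weight at most $\eta A$ so that every vertex has at most $h$ superiors.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:DS} with $a\ge2/\eta$ and choose an outcome $Z$ of weight
at most $\eta A/2$. Delete all edges which meet $Z$; they have total weight at
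most $\eta A/2$. The resulting graph, in which the vertices of $Z$ are isolated,
has treedepth at most $b=b(\eta)$. Fix a rooted forest which shows this, and let
$\Phi_x$ be the set of descendants of a vertex $x$. Put $\kappa=\eta/(2b)$.

We go through the vertices $x$ one by one. For each component $K$ of the current
graph restricted to $\Phi_x\setminus\{x\}$, we delete the edges between $x$ and
$K$ if their total weight is less than $\kappa w(K)$. The weight deleted in all
these steps is at most
\[ \sum_x\kappa\,w(\Phi_x)\le\kappa bA=\eta A/2. \]
Just after $x$ is treated, the components $K$ which are still joined to $x$ have
total weight at most $w(x)/\kappa$. Later deletions can only make components
smaller. Hence, if $K_x$ denotes the component of $x$ in the final graph
restricted to $\Phi_x$, then $w(K_x)\le(1+1/\kappa)w(x)$.

Let $u$ be a superior of $v$ in the final graph, and consider a path which shows
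this. Every edge joins a vertex to an ancestor, so the path contains a vertex $x$
which is an ancestor of all its vertices. Thus $x$ is one of at most $b$
ancestors of $v$, we have $u\in K_x$, and $w(u)\ge w(x)$. The set $K_x$ contains
at most $1+1/\kappa$ vertices of weight at least $w(x)$. So the assertion holds
with $h=\lceil b(1+1/\kappa)\rceil$.
\end{proof}

Put $\Lambda=\lceil\sqrt L\rceil$. An \textit{$h$-trimmed diagram} is a reduced
diagram together with a set of \textit{retained} arcs, each of weight at least
$\Lambda$, which satisfies the following condition. Let $G$ be the plane
multigraph whose vertices are the cells, weighted by their lengths, and whose
edges are dual to the retained arcs. Then every cell has at most $h$ superiors in
$G$. The interior vertices of the retained arcs are called \textit{links}.

A \textit{cluster of level} $\ell$ is a component of the subgraph of $G$ induced
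by the cells of length at most $\ell$, provided that it contains a cell of length
exactly~$\ell$. These cells form the \textit{top} of the cluster. The components
which remain after removing the top of a cluster $C$ are clusters of lower
levels, called the \textit{children} of $C$. The \textit{neighbours} of $C$ are
the cells outside $C$ which are adjacent to it in $G$; they are longer than
$\ell$. The top cells and the neighbours of $C$ are superiors of every cell of
$C$, and distinct clusters have disjoint tops. Consequently:
\begin{itemize}
\item every cluster has at most $h$ top cells and at most $h$ neighbours;
\item every cell lies in at most $h$ clusters.
\end{itemize}

Let $|C|$ be the number of cells in $C$ and let $A(C)$ be the sum of their
lengths. A link \textit{belongs to} $C$ if at least one of its corners lies in a
cell of $C$, and $W(C)$ denotes the number of such links. Some of these links
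have their other corner in a neighbour of $C$. Let $X(C)$ be the set of variables
of these outside corners, and for $x\in X(C)$ let $\mu_C(x)$ be the number of
these corners with variable $x$. A cell has at most one corner with a given
variable, so $\mu_C(x)\le h$. We put
\[ X_t(C)=\{x\in X(C):\mu_C(x)\ge t\}\qquad(1\le t\le h). \]

Next we define the analogue of an abstract diagram. An \textit{isomorphism}
between clusters $C$ and $\tilde C$, in possibly different $h$-trimmed diagrams
over possibly different sets of relators, is a pair of bijections
$C\to\tilde C$ and $X(C)\to X(\tilde C)$ with the following properties.
\begin{itemize}
\item The lengths of the cells are preserved.
\item The links belonging to $C$ correspond to those belonging to $\tilde C$,
with the same signs. Here a corner in the cluster is specified by its cell and
its number, and an outside corner by its variable.
\item Two cells in the top of the same cluster $C'\subseteq C$ carry the same
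relator if and only if their images do.
\end{itemize}
An isomorphism class is called a \textit{type}. The set of types depends on $m$,
$L$ and $h$, but not on the random set $R$. A type does not record coincidences
between relators in the tops of different clusters, nor the distances between the
places where the cluster touches its neighbours. This is why there are few types.

\begin{lemma}\label{lem:types}
Let $h\ge1$ and $\delta>0$. If $L$ is large enough in terms of $h$ and $\delta$,
then for every $a$ there are at most $e^{\delta a}$ types of clusters $C$ with
$A(C)=a$.
\end{lemma}

\begin{proof}
We may assume that $a\ge L\ge\Lambda$. Let $P$ be the connected plane multigraph
formed by $C$, its neighbours, and the retained arcs with at least one side in
$C$. Each of these arcs uses at least $\Lambda$ corners of $C$. So $P$ has
$N\le a/\Lambda$ edges and at most $N+1$ vertices. We record the following data.

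First, we record $P$ as a rooted planar map. Tutte~\cite{T63} showed that the
number of rooted planar maps with $N$ edges is
$2\cdot3^N(2N)!/(N!(N+2)!)$, which is at most $12^N$. The root determines an
ordering of the vertices and edges of $P$, in which we list the remaining data.

Second, for each vertex we record whether it lies in $C$, and the direction in
which its corners are numbered. Each cell of $C$ lies in the top of exactly one
cluster, and we give it a label from $\{1,\dots,h\}$ so that two cells of one top
have equal labels exactly when they carry the same relator. For each edge we
record its sign, and for each of its two ends whether, among the ends of edges of
$P$ at that cell, it comes first in the numbering. This gives at most
$(4h)^{N+1}8^N$ possibilities.

Third, for each cell of $C$ we go through its numbered corners in order. We
record the lengths of the alternating runs of corners which are not in links
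and of corners on one retained arc, allowing empty runs of the first kind. The
sum of all these integers is at most $a$.

Fourth, we list $X(C)$ relator by relator, and within one relator by increasing
number. For a neighbour $g$, the variables on one arc of $P$ form an interval of
this list, and the successive arcs of $g$ give disjoint intervals in increasing
order. We record the number of elements before the first of these intervals and
between consecutive ones. For each neighbour the sum of these integers is at most
$|X(C)|\le a$.

These data determine the type. Indeed, they give the lengths of the cells of $C$
and, for each side of each arc, the interval of corners or of elements of $X(C)$
which it occupies. The sign tells us whether the two intervals are matched in the
same or in the opposite order.

In the last two steps we record at most $5N+1\le J$ non-negative integers, where
$J=\lfloor6a/\Lambda\rfloor$, and their sum is at most $(h+1)a$. There are at
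most $\binom{(h+1)a+J}{J}$ ways to do so. Altogether, the number of types is at
most $(2h\Lambda)^{C_0a/\Lambda}$ for an absolute constant $C_0$. This is at most
$e^{\delta a}$ once $\Lambda$ is large enough.
\end{proof}

For a finite set $U$, a \textit{test on} $U$ is a function
$\phi:Q^U\to[0,\infty)$ whose mean with respect to the uniform measure is at
most~$1$. We also regard it as a test on any set containing $U$. A test on the
empty set is a number in $[0,1]$. The next lemma is how we deal with repeated
relators. It is a pointwise form of the submodularity behind Shearer's entropy
inequality~\cite{CGFS}, and it replaces the ordering of relators by multiplicity
used in~\cite{O04} and~\cite{AFL}.

\begin{lemma}\label{lem:uncross}
Let $V$ be a finite set, let $\mu:V\to\{0,\dots,h\}$, and let
$\phi_1,\dots,\phi_n$ be tests on subsets $U_1,\dots,U_n$ of $V$. Assume that
each $x\in V$ lies in at most $\mu(x)$ of the sets $U_j$. Then there are tests
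$\psi_t$ on $\{x:\mu(x)\ge t\}$, for $1\le t\le h$, such that
\[ \prod_{t=1}^h\psi_t\ge\prod_{j=1}^n\phi_j\qquad\text{everywhere on }Q^V. \]
\end{lemma}

\begin{proof}
Suppose that neither of $U_i$, $U_j$ contains the other. Let $\bar\phi_i$ be the
average of $\phi_i$ over the coordinates in $U_i\setminus U_j$. It is a test on
$U_i\cap U_j$. The function $\phi_i\phi_j/\bar\phi_i$, where $0/0=0$, is a test
on $U_i\cup U_j$, because its average over the same coordinates is at most
$\phi_j$. Replace $\phi_i$ and $\phi_j$ by these two tests. This changes neither
the product nor the number of sets containing any given $x$, and it increases
$\sum_j|U_j|^2$.

After finitely many such steps the sets form a chain, say
$U_1\supseteq U_2\supseteq\cdots$. Then $U_t\subseteq\{x:\mu(x)\ge t\}$. In
particular, for $t>h$ the set $U_t$ is empty and $\phi_t\le1$. Take
$\psi_t=\phi_t$, or $\psi_t=1$ if $t>n$.
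\end{proof}

We fix a rule for choosing the pairs in this proof, so that the tests $\psi_t$
are determined by the sets $U_j$ and the tests $\phi_j$. We can now prove the
main estimate.

\begin{lemma}\label{lem:main}
Let $h\ge1$ and $\delta>0$, and let $L$ be large enough in terms of $h$ and
$\delta$. If $R=\bigcup_{\ell\ge L}R_\ell$ has density at most $d$, then with
probability at least $1-e^{-\delta L/2}$ every $h$-trimmed diagram $\diag$ over
$R$ has at most
\[ \big(d+2h^2\delta+1/L\big)A(\diag) \]
links.
\end{lemma}

\begin{proof}
Choose a representative $C_T$ of each type $T$. For each child of $C_T$, fix an
isomorphism to the representative of its type. We shall define random tests
$\phi_{T,t}$ on $X_t(C_T)$, for $1\le t\le h$, by induction on the level $\ell$
of $T$. They will depend only on the sets $R_{\ell'}$ with $\ell'\le\ell$. Then
we shall show that they must be large whenever $T$ occurs in a diagram over $R$.

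Let $C=C_T$. Its top cells fall into classes $1,\dots,k$ according to their
relators. Let $n_i$ be the size of class $i$, so that $\sum_i n_i\le h$. We name
the variables of class $i$ by $(i,1),\dots,(i,\ell-1)$. The neighbours of $C$ are
longer than $\ell$, so these variables do not belong to $X(C)$. Put
\[ V=X(C)\cup\big(\{1,\dots,k\}\times\{1,\dots,\ell-1\}\big), \]
and define $\mu=\mu_C$ on $X(C)$ and $\mu(i,j)=n_i$. The neighbours of a child
$C'$ are top cells or neighbours of $C$, so $X(C')\subseteq V$. Consider the
following tests on subsets of $V$.
\begin{enumerate}
\item[(a)] For each child $C'$, of type $T'$, we take the tests $\phi_{T',t}$,
$1\le t\le h$, transported to the sets $X_t(C')$.
\item[(b)] For each link which belongs to $C$ but to none of its children, with
variables $x,x'\in V$ and sign $\sigma$, we take the function on $Q^{\{x,x'\}}$
which equals $q$ if $y_x=\sigma y_{x'}$ and $0$ otherwise. By~(\ref{eq:link}) we
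have $x\ne x'$, so this is a test.
\end{enumerate}
A link belongs to at most one child. Hence the number of these tests which
involve $x\in V$ equals the number of corners with variable $x$ in the links
belonging to $C$. This number is at most $\mu(x)$. Let $K_t=\{i:n_i\ge t\}$.
Lemma~\ref{lem:uncross} gives tests $\psi_t$ on
\[ X_t(C)\cup\big(K_t\times\{1,\dots,\ell-1\}\big)\qquad(1\le t\le h) \]
whose product is at least the product of all the tests in (a) and~(b). They
depend only on the sets $R_{\ell'}$ with $\ell'<\ell$.

Now we reveal $R_\ell$. For $y\in Q^{X_t(C)}$ put
\begin{equation}\label{eq:chi}
\chi_t(y)=\big(2q^{d\ell}\big)^{-|K_t|}
\sum_{(r_i)_{i\in K_t}}\psi_t\big(y,(\tau(r_i))_{i\in K_t}\big),
\end{equation}
where the sum is over tuples of distinct words from $R_\ell$. If $K_t$ is empty,
then $\chi_t=\psi_t$. Let $M_t$ be the mean of $\chi_t$ over $y$. The set
$R_\ell$ is independent of $\psi_t$ and satisfies~(\ref{eq:density}), and the map
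$\tau$ is at most $2m$-to-one. Therefore
\[ \E M_t\le
\bigg(\frac{2m\,q^{\ell-1}\,q^{-(1-d)\ell}}{2q^{d\ell}}\bigg)^{|K_t|}
=\Big(\frac mq\Big)^{|K_t|}\le1. \]
If $M_t\le e^{2\delta A(C)}$, we set $\phi_{T,t}=e^{-2\delta A(C)}\chi_t$.
Otherwise we set $\phi_{T,t}=0$ and say that $(T,t)$ \textit{fails}. In both cases
$\phi_{T,t}$ is a test, which completes the construction.

By Markov's inequality and Lemma~\ref{lem:types}, the probability that some pair
$(T,t)$ fails is at most
\[ \sum_{a\ge L}h\,e^{\delta a}e^{-2\delta a}\le e^{-\delta L/2} \]
for large $L$. From now on we assume that no pair fails.

Let $C$ now be a cluster of type $T$ in an $h$-trimmed diagram over $R$, and take
any isomorphism between $C$ and $C_T$. It assigns to each element of $X(C_T)$ the
value of the corresponding variable of $X(C)$. We claim that, at these values,
\begin{equation}\label{eq:claim}
\prod_{t=1}^h\phi_{T,t}\ge q^{W(C)-dA(C)}\,2^{-|C|}
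\exp\Big(-2h\delta\sum_{C'\subseteq C}A(C')\Big),
\end{equation}
where the sum is over all clusters contained in $C$, including $C$ itself.

We use induction on the level $\ell$. The top classes of $C$ carry distinct
relators $r_1,\dots,r_k\in R_\ell$. Giving the variable $(i,j)$ the value
$\tau_j(r_i)$, we obtain a point of $Q^V$, at which we evaluate all the tests.
By~(\ref{eq:link}), every test in~(b) equals $q$. Let $W_0$ be the number of
these tests. The isomorphism restricts to isomorphisms between the children of
$C$ and those of $C_T$, so the induction hypothesis applies to the tests in~(a).
The tuple $(r_i)_{i\in K_t}$ gives one of the terms in~(\ref{eq:chi}), and
$\sum_t|K_t|$ is the number $n$ of top cells. Hence
\[ \prod_t\phi_{T,t}\ge\frac{e^{-2h\delta A(C)}}{(2q^{d\ell})^{n}}\prod_t\psi_t
\ge\frac{e^{-2h\delta A(C)}}{(2q^{d\ell})^{n}}\;q^{W_0}
\prod_{C'}\prod_t\phi_{T',t}, \]
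where $C'$ runs over the children of $C$ and $T'$ is the type of $C'$. With sums
over the children, we have $W(C)=W_0+\sum W(C')$, $A(C)=n\ell+\sum A(C')$ and
$|C|=n+\sum|C'|$. This proves~(\ref{eq:claim}).

Finally, let $C$ be a component of the graph $G$ of an $h$-trimmed diagram over
$R$. It is a cluster without neighbours, so $X(C)$ is empty and the left-hand side
of~(\ref{eq:claim}) is at most~$1$. Every cell lies in at most $h$ clusters, so
$\sum_{C'\subseteq C}A(C')\le hA(C)$. Taking logarithms to the base $q\ge3$, we get
\[ W(C)\le dA(C)+|C|+2h^2\delta A(C). \]
It remains to note that $|C|\le A(C)/L$ and to sum over the components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Put $\eta=\eps/6$, take $h=h(\eta)$ from Lemma~\ref{lem:trim}, and let
$\delta=\eta/(2h^2)$ and $c=\delta/2$. Let $L$ be so large that
Lemma~\ref{lem:main} applies, $(4\Lambda+1)/L\le\eta$, and $(1-2d-\eps)L>1$.
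Assume that the conclusion of Lemma~\ref{lem:main} holds, which happens with
probability at least $1-e^{-cL}$.

Let $\diag$ be a reduced diagram over $R$, with $F\ge1$ cells and area
$A\ge LF$. Consider the plane multigraph whose vertices are the cells and whose
edges are dual to the arcs of weight at least $\Lambda$. The edges at a cell $f$
have total weight at most $|f|$. By Lemma~\ref{lem:trim}, we can discard arcs of
total weight at most $\eta A$ and obtain an $h$-trimmed diagram. Let $W$ be the
number of its links.

There are at most $4F$ arcs. The number of edges of an arc exceeds its weight by
one, so an arc of weight less than $\Lambda$ has at most $\Lambda$ edges. Hence,
by Lemma~\ref{lem:main},
\begin{equation}\label{eq:inner}
I(\diag)\le W+\eta A+4\Lambda F
\le\Big(d+2\eta+\frac{4\Lambda+1}{L}\Big)A\le\Big(d+\frac\eps2\Big)A.
\end{equation}

If $\diag$ is a van Kampen diagram, then $A-2I(\diag)$ is the number of edges with
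exactly one side in a cell. Thus
\[ |\partial\diag|\ge A-2I(\diag)\ge(1-2d-\eps)A, \]
as required. The inequality holds in particular for diagrams over any finite
subset of $R$. Such a subset therefore defines a group with a linear
isoperimetric function, that is, a hyperbolic group~\cite{G87}.

A spherical diagram has $I(\diag)=A/2$, which contradicts~(\ref{eq:inner}). So
there is no reduced spherical diagram over $R$, and this implies that the
presentation complex of $\pres$ is aspherical~\cite{Ge87}. Consequently the group
has cohomological dimension at most two and is
torsion-free~\cite[Section~VIII.2]{Br}. If a generator were trivial, it would
bound a reduced van Kampen diagram with at least one cell, and we would get
$1\ge(1-2d-\eps)L$. Hence the group is non-trivial and, being torsion-free,
infinite.
\end{proof}

We end with a remark on the probability in Theorem~\ref{th1}(ii). Our lower bound
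comes from excluding all relators below a length which tends to infinity as
$\theta$ decreases to $1/2$, so it is extremely small near the transition. It
would be interesting to find the true behaviour of the probability that $\tg$ is
infinite as $\theta\to1/2$.

\end{document}
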